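\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Finite spectral rigidity]{Finite spectral rigidity of complex projective spaces and Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full Laplace spectrum is known to determine the Fubini--Study metric among K\"ahler metrics. We show that for $n\geq6$ the ratio of two eigenvalues determines it, up to scale, among all Riemannian metrics in a $C^0$ neighborhood on $\C P^n$. Finitely many eigenvalues suffice in the same sense for every projective space other than a sphere, and for every Grassmannian of $m$-planes in $\K^{m+n}$ with $m\neq n$. We also prove a sharp inequality, valid on every closed manifold, between the first two distinct positive eigenvalues and the triple products of first eigenfunctions. Its equality case characterizes the compact rank one symmetric spaces.
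\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

Let $(M,g)$ be a closed connected smooth Riemannian manifold and $\Delta=d^*d$ its Laplacian on functions. We list the eigenvalues, with multiplicity, as
$$0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots.$$
Since Milnor's example \cite{Mil} it has been known that they do not determine $(M,g)$ in general. They are expected to do so for the most symmetric spaces, in particular for $\C P^n$ with the Fubini--Study metric $g_0$.

Among \emph{K\"ahler} manifolds this expectation has been confirmed. Tanno \cite{Ta1} treated $n\leq6$. Chen and Vanhecke \cite{CV} posed the problem for the spectrum on forms of any one degree, and Li \cite{Li} solved it for each positive even degree with at most two exceptional dimensions. Recently Liu and Xu \cite{LX} settled all degrees and dimensions, including the case of functions.

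Among \emph{Riemannian} manifolds less is known. The spectrum on functions determines the round spheres of dimension at most six \cite{Ta1} and the real projective spaces \cite{LXZ}, and it determines every round sphere among nearby metrics \cite{Ta2}. For the other projective spaces and for most Grassmannians, the work of Guillemin \cite{Gu}, Michel \cite{Mic}, Tsukamoto \cite{Ts} and Gasqui--Goldschmidt \cite{GG} shows that isospectral deformations are trivial to first order.

The proofs of these results rest on the behavior of $\lambda_j$ as $j\to\infty$, and those for K\"ahler manifolds also use Chern class identities. This leads to the following question.

\begin{question}\label{question}
Can the Fubini--Study metric be recognized from its eigenvalues when the competing metric is not assumed to be K\"ahler? How many eigenvalues are needed?
\end{question}

By a theorem of Colin de Verdi\`ere \cite{CdV}, any finite part of the spectrum can be prescribed on any closed manifold of dimension at least three. So finitely many eigenvalues can at best determine a metric among nearby ones. Even this asks finitely many equations to isolate a point of an infinite-dimensional space. Our first purpose is to show that they do, and that a single equation is usually enough.

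\begin{theorem}\label{thm:two}
Let $(X,g_0)$ be $\C P^n$ with $n\geq6$, $\mathbb HP^n$ with $n\geq5$, or $\R P^n$ with $n\geq8$, and let $N$ be the multiplicity of $\lambda_1(g_0)$. There is $\delta>0$ such that every Riemannian metric $g$ on $X$ with
\begin{equation}\label{close}
e^{-\delta}g_0\leq g\leq e^{\delta}g_0
\end{equation}
satisfies
$$\frac{\lambda_{N+1}(g)}{\lambda_N(g)}\leq\frac{\lambda_{N+1}(g_0)}{\lambda_N(g_0)}.$$
Equality holds if and only if $g$ is isometric to a constant multiple of $g_0$.
\end{theorem}

For $\C P^n$ we have $N=n(n+2)$, and the right-hand side is $2(n+2)/(n+1)$. Condition \eqref{close} involves no derivatives of $g$, so it gives no control of the curvature or of the geodesic flow. Critical metrics of the ratios $\lambda_{k+1}/\lambda_k$ were studied by El Soufi and Ilias \cite{EI}.

With more eigenvalues we reach the remaining projective spaces, and also spaces of higher rank.

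\begin{theorem}\label{thm:finite}
Let $(X,g_0)$ be the Cayley plane, or the Grassmannian of $m$-planes in $\K^{m+n}$, where $\K=\R,\C,\mathbb H$ and $m\neq n$. There are an integer $J$ and a number $\delta>0$ such that every Riemannian metric $g$ satisfying \eqref{close} and
$$\lambda_j(g)=\lambda_j(g_0)\qquad(1\leq j\leq J)$$
is isometric to $g_0$.
\end{theorem}

This includes $\C P^n$ for every $n\geq2$.

\begin{remark}\label{rem:GH}
Fix $\Lambda_0\geq0$. Both theorems remain true for manifolds $M$ with $\dim M=\dim X$, $\operatorname{Ric}\geq-\Lambda_0$, and Gromov--Hausdorff distance at most $\delta$ from $X$. Here $\delta$ depends also on $\Lambda_0$.
\end{remark}

Theorem \ref{thm:finite} upgrades the first order rigidity recalled above, and it yields a finite form of the theorem of Liu and Xu.

\begin{corollary}\label{cor:finite}~
\begin{enumerate}
\item Let $X$ and $J$ be as in Theorem \ref{thm:finite}. If $\lambda_1,\dots,\lambda_J$ are constant along a $C^0$-continuous path of metrics starting at $g_0$, then all metrics on the path are isometric to $g_0$.
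\item Consider a class of compact K\"ahler manifolds of complex dimension $n\geq2$ with uniform upper bounds on the diameter and on each $|\nabla^k\mathrm{Rm}|$, and a uniform positive lower bound on the volume. Then finitely many eigenvalues determine $(\C P^n,g_0)$ in this class, up to holomorphic isometry.
\end{enumerate}
\end{corollary}

Our second purpose is to see what the lowest eigenvalues say with no closeness assumption. Throughout the paper, \emph{integrals are taken with respect to the volume measure normalized to have mass one}. Let $\Phi_1,\dots,\Phi_N$ be an orthonormal basis of the first eigenspace of $M$. The number
$$T(M):=\sum_{i,j,k=1}^N\Big(\int_M\Phi_i\Phi_j\Phi_k\Big)^2$$
does not depend on the basis. We count the circle among the compact rank one symmetric spaces.

\begin{theorem}\label{thm:gap}
Let $M$ be any closed connected Riemannian manifold and $N$ the multiplicity of $\lambda_1$. Then
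\begin{equation}\label{gap}
T(M)\geq N(N-1)-N(N+1)\frac{\lambda_1}{\lambda_{N+1}-\lambda_1}.
\end{equation}
Equality holds if and only if there is a Riemannian submersion with minimal fibers from $M$ onto a compact rank one symmetric space with the same $\lambda_1,\dots,\lambda_{N+1}$.
\end{theorem}

\begin{corollary}\label{cor:gap}
Let $X$ be a compact rank one symmetric space whose first eigenvalue has multiplicity $N$. If $M$ has the same dimension, volume and $\lambda_1,\dots,\lambda_{N+1}$ as $X$, then $T(M)\geq T(X)$, with equality if and only if $M$ is isometric to $X$. In particular, a manifold isospectral to a round sphere is round if and only if $\int f^3=0$ for every first eigenfunction $f$.
\end{corollary}

For comparison, a general manifold is determined by all of its eigenvalues together with all triple products of eigenfunctions (see \cite{SS}). We do not settle the global form of Question \ref{question}, nor its analogue for spheres. By Corollary \ref{cor:gap}, each is equivalent to the inequality $T(M)\leq T(X)$ for manifolds $M$ isospectral to $X$.

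Our starting point is the elementary identity $\int|\nabla f^2|^2=\frac43\int f^3\Delta f$. Expanded in eigenfunctions, it is a sum rule which appears in \cite{CGMPT} and is the first of the ``bootstrap'' equations of Bonifacio and Hinterbichler \cite{BH}. They used these equations to bound eigenvalue ratios of Einstein manifolds. They found that round spheres are extremal when the triple products of first eigenfunctions vanish and the Lichnerowicz spectrum is bounded below suitably. We make no curvature assumption. We apply the identity to a whole eigenspace at once, and then to $M$ and the model $X$ simultaneously. The resulting formula bounds all high frequency errors by finitely many integrals of low eigenfunctions.

\subsection*{Outline of this paper}
Section \ref{sec2} contains the sum rule and the proof of Theorem \ref{thm:gap}. Section \ref{sec3} collects algebraic facts on projective spaces and some uniform Sobolev estimates. Theorems \ref{thm:two} and \ref{thm:finite} are proved in Section \ref{sec4}. Each proof uses one technical proposition, and these two are established in the Appendix, Section \ref{sec5}.

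\section{A sharp estimate for the first two eigenvalues}\label{sec2}

We first fix some notation. Let $V=\R^N$ and let $S$ be the space of symmetric $N\times N$ matrices, with $\la A,A'\ra=\tr AA'$. We write $A(x)=\la Ax,x\ra$. Symmetric bilinear forms on $S$ are identified with operators on $S$ and with $4$-tensors. For a symmetric $3$-tensor $c$ and $v,w\in V$ put
$$c_k=(c_{ijk})_{i,j}\in S,\qquad c_v=\sum_kv_kc_k,\qquad c(v,w)=c_vw\in V.$$
We attach to $c$ the operators $C:S\to V$ and $K:S\to S$ given by
$$(CA)_k=\la c_k,A\ra,\qquad KA=\sum_kc_kAc_k.$$
Thus $C^*v=c_v$. An unmarked norm $\|\cdot\|$ is the $L^2$ norm.

\subsection{The sum rule}\label{sec:sum}
Suppose that $\lambda_{N+1}\geq r\lambda_N$ for some $r>1$, and put $\lambda=\lambda_N$. Let $\Phi=(\Phi_1,\dots,\Phi_N):M\to V$ be an orthonormal basis of the sum of the eigenspaces of $\lambda_1,\dots,\lambda_N$. Then
$$\Delta\Phi=\lambda(I-D)\Phi$$
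with $D\in S$ positive semidefinite. Set
$$c_{ijk}=\int\Phi_i\Phi_j\Phi_k,\qquad Q_{ijkl}=\int\Phi_i\Phi_j\Phi_k\Phi_l.$$
For $A\in S$ we have
\begin{equation}\label{decomp}
A(\Phi)=\tr A+\la CA,\Phi\ra+R_A,
\end{equation}
where $R_A$ is orthogonal to $1,\Phi_1,\dots,\Phi_N$. By the choice of $r$, the form
$$\tau(A,A'):=\int R_A\,(\lambda^{-1}\Delta-r)R_{A'}$$
is positive semidefinite. Put $\tilde\tau_{ijkl}=\tau_{ij,kl}+\tau_{ik,jl}+\tau_{il,jk}$ and
\begin{equation}\label{Rc}
\begin{split}
\mathcal R_c(A,A'):={}&2r\la A,A'\ra+2(r-1)\la KA,A'\ra\\
&-(2r-4)\tr A\tr A'-(2r-3)\la CA,CA'\ra.
\end{split}
\end{equation}

\begin{lemma}\label{lem:sum}
For every $v\in V$,
\begin{equation}\label{sum}
\begin{split}
(3r-4)Q(v,v,v,v)={}&3r|v|^4+3(r-1)|c(v,v)|^2-3\tau(vv^T,vv^T)\\
&+3\la Dc(v,v),c(v,v)\ra-4Q(v,v,v,Dv).
\end{split}
\end{equation}
Consequently
\begin{equation}\label{polar}
(3r-4)\int R_AR_{A'}=\mathcal R_c(A,A')-\tilde\tau(A,A')+\mathcal D(A,A'),
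\end{equation}
where $\mathcal D$ is linear in $D$, with coefficients that are polynomials in $c$ and $Q$.
\end{lemma}

\begin{proof}
Let $f=\la v,\Phi\ra$. Integration by parts gives
$$\lambda^{-1}\int|\nabla f^2|^2=\tfrac43\lambda^{-1}\int f^3\Delta f=\tfrac43Q(v,v,v,v-Dv).$$
By \eqref{decomp} with $A=vv^T$, the left-hand side equals
$$\la(I-D)c(v,v),c(v,v)\ra+r\|R_A\|^2+\tau(A,A).$$
Since $\|R_A\|^2=Q(v,v,v,v)-|v|^4-|c(v,v)|^2$, this proves \eqref{sum}.

The totally symmetric $4$-tensors belonging to $3|v|^4$, $3|c(v,v)|^2$ and $3\tau(vv^T,vv^T)$ are
$$\tr A\tr A'+2\la A,A'\ra,\qquad\la CA,CA'\ra+2\la KA,A'\ra,\qquad\tilde\tau(A,A').$$
Now \eqref{polar} follows from $\int R_AR_{A'}=Q(A,A')-\tr A\tr A'-\la CA,CA'\ra$.
\end{proof}

\subsection{Background on rank one symmetric spaces}\label{sec:cross}
The following facts are standard (see \cite{Be}). Let $X=\K P^n$ and $a=\dim_\R\K$. We include the Cayley plane as the case $(n,a)=(2,8)$, and the sphere $S^a$ as the case $n=1$. Put $\nu=a(n+1)/2$.

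If the closed geodesics have length $2\pi$, the distinct eigenvalues are $k(k+\nu-1)$, $k\geq0$. The eigenspaces are irreducible under the isometry group. The multiplicity of $\lambda_1$ and the ratio $\lambda_{N+1}/\lambda_1$ are
\begin{equation}\label{Nr}
N=n(\nu+1),\qquad r=2+\frac2\nu.
\end{equation}
These two numbers determine $X$ up to scale. The first eigenfunctions give the standard embedding of $X$ in the sphere $|x|^2=N$ of $V$. Their pairwise products lie in the sum of the eigenspaces with $k\leq2$, so that $\tau=0$ on $X$.

We shall also use the theorem of Little \cite{Lit} and Sakamoto \cite{Sa}: a closed connected submanifold of Euclidean space all of whose geodesics are circles is, up to a similarity, a standardly embedded compact rank one symmetric space in an affine subspace.

\subsection{Proof of Theorem \ref{thm:gap}}\label{sec:gap}
Take $r=\lambda_{N+1}/\lambda_1$, and note that $D=0$. If $r\leq2$, the right-hand side of \eqref{gap} is negative, so we assume $r>2$. Setting $A=A'=I$ in \eqref{polar} gives
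\begin{multline*}
(3r-4)\|R_I\|^2+(2r-3)|CI|^2+\tau(I,I)+2\tr\tau\\
=2(r-1)T(M)+2rN-(2r-4)N^2.
\end{multline*}
Every term on the left is nonnegative, which proves \eqref{gap}. Equality holds if and only if
\begin{equation}\label{equality}
\tau=0,\qquad|\Phi|^2\equiv N.
\end{equation}
These conditions hold on a compact rank one symmetric space. Pull-back by a Riemannian submersion with minimal fibers commutes with the Laplacians \cite{Wa}, and hence preserves normalized integrals. This proves the ``if'' part.

Conversely, assume \eqref{equality}. Define $\nu>0$ by $r=2+2/\nu$, and scale the metric so that $\lambda=\nu$. Since $\tau=0$, we have $\Delta R_A=(2\nu+2)R_A$ for all $A$. The matrix $\Gamma=(\la\nabla\Phi_i,\nabla\Phi_j\ra)=\frac12(2\nu-\Delta)(\Phi\Phi^T)$ is therefore equal to $\Gamma_c(\Phi)$, where
\begin{equation}\label{Gamma}
\Gamma_c(x)=(\nu+1)I+\frac{\nu+2}2\,c_x-xx^T.
\end{equation}
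From $|\Phi|^2=N$ we get $\Gamma\Phi=0$, that is,
\begin{equation}\label{idem}
c(\Phi,\Phi)=\gamma\Phi,\qquad\gamma:=\frac{2(N-\nu-1)}{\nu+2}.
\end{equation}
Differentiating, we find $c_\Phi w=\frac\gamma2w$ for $w$ in the image of $d\Phi$, which is also the image of $\Gamma$. Such $w$ are orthogonal to $\Phi$. By \eqref{Gamma},
$$\Gamma=\kappa\Pi,\qquad\kappa:=\tfrac12(N+\nu+1),$$
where $\Pi$ is the orthogonal projection onto the image of $d\Phi$.

By continuity, $\Phi$ has constant rank. So it maps small open sets onto embedded pieces of submanifolds. The polynomial vector fields $x\mapsto\Gamma_c(x)v$ are tangent to each piece and span its tangent spaces. By uniqueness of integral curves, two pieces through the same point coincide near that point. As $M$ is compact, $X:=\Phi(M)$ is a closed embedded submanifold. If $X$ carries $\kappa^{-1}$ times the induced metric, then $\Phi:M\to X$ is a Riemannian submersion.

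Let $x(t)$ be a geodesic of $X$ with $|x'|=1$ in $V$. Along it,
$$\kappa\Pi'=\frac{\nu+2}2\,c_{x'}-x'x^T-xx'^T,$$
and $\Pi'$ maps normal vectors to tangent vectors. Since $x''=\Pi'x'$, we have $\kappa x''=\frac{\nu+2}2c(x',x')-x$. Put $y=\frac{\nu+2}2c(x',x'')$. Using $\la x,x''\ra=-1$, we obtain
$$\kappa x'''=2y-x',\qquad\kappa\Pi'x''=y+x'.$$
The second equation shows that $y$ is tangent, and then the first shows that $x'''$ is tangent. Differentiating $\Pi x''=0$ now gives $x'''=-\Pi'x''$. Hence $y=0$ and $\kappa x'''=-x'$.

All geodesics of $X$ are thus circles, of length $2\pi$ in the rescaled metric. By the theorem of Little and Sakamoto, $X$ is a standardly embedded compact rank one symmetric space. It lies in no affine hyperplane, so its first eigenvalue has multiplicity $N$.

Finally, $\nu\Phi=\Delta_M\Phi$ is the sum of the normal vector $(\Delta_Xx)\circ\Phi$ and a tangent vector given by the mean curvature of the fiber. Since $\Phi$ is normal, the fibers are minimal and $\Delta_Xx=\nu x$. So $\lambda_1(X)=\nu$ and $\lambda_{N+1}(X)=2\nu+2$, as required. \qed

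\begin{proof}[Proof of Corollary \ref{cor:gap}]
The right-hand side of \eqref{gap} equals $T(X)$. If $T(M)=T(X)$, the base of the submersion is isometric to $X$ by \eqref{Nr}. Equality of dimensions makes the submersion a covering, and equality of volumes makes it an isometry. For a sphere, $T(X)=0$.
\end{proof}

\section{Preliminaries}\label{sec3}

\subsection{The cubic form of a projective space}
Let $X\subset V$ be a standardly embedded projective space with $n\geq2$, and let $N,r$ be given by \eqref{Nr}. Denote the objects of Section \ref{sec:sum} for $X$ by $c^0,C_0,K_0,Q_0$. On $X$ we have $|x|^2=N$ and, by \eqref{idem},
\begin{equation}\label{qj}
q_j(x):=c^0_j(x)-\gamma x_j=0,\qquad\gamma=\frac{2(n-1)(\nu+1)}{\nu+2}>0.
\end{equation}
Comparison with \eqref{decomp} gives $C_0I=0$ and $C_0C_0^*=\gamma I$. The subspaces
$$S_0=\R I,\qquad S_1=C_0^*V,\qquad S_-=\{A\in S:A(x)=0\text{ on }X\}$$
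are therefore mutually orthogonal. Let $S_+$ be the orthogonal complement of their sum, and let $P_0,P_1,P_-,P_+$ be the orthogonal projections onto the four subspaces.

We say that a family of functions on $V$ \emph{cuts out} a submanifold if the functions vanish on it and their differentials span its conormal space at every point.

\begin{lemma}\label{lem:model}
The functions $q_j$ cut out $X$. Moreover
\begin{equation}\label{Q0}
Q_0=NP_0+\gamma P_1+\theta P_+,\qquad\mathcal R_{c^0}=\rho P_+,
\end{equation}
where
\begin{equation}\label{rho}
\rho=(3r-4)\theta=\frac{4(\nu+1)(\nu+n+1)}{\nu(\nu+2)}=2r+\frac{2\gamma}\nu.
\end{equation}
In particular, $\gamma>\rho$ if and only if $n>3+4/a$.
\end{lemma}

\begin{proof}
The differential of $(q_j)$ at $x\in X$ is $2c^0_x-\gamma$. The matrix \eqref{Gamma} vanishes on the normal space. So the eigenvalues of $c^0_x$ there are $\gamma$ and $-2(\nu+1)/(\nu+2)$. Neither equals $\gamma/2$, which proves the first assertion.

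The equivariant map $A\mapsto A(x)|_X$ kills $S_-$. It sends $S_0$ and $S_1$ to the constants and the first eigenspace, and it embeds $S_+$ in the next eigenspace. That eigenspace is irreducible, so $Q_0$ has the stated form for some $\theta>0$. The formula for $\mathcal R_{c^0}$ is then \eqref{polar}.

To find $\rho$, take $A=xx^T$ with $x\in X$. Then $P_-A=0$, $|P_0A|^2=N$ and $|P_1A|^2=\gamma N$. Hence \eqref{Rc} gives
$$\rho\,(N^2-N-\gamma N)=\mathcal R_{c^0}(A,A)=4N^2+\gamma^2N.$$
Substituting the values of $N$ and $\gamma$, we have
$$N-1-\gamma=\frac{\nu(N+1)}{\nu+2},\qquad4N+\gamma^2=\frac{4(\nu+1)(\nu+n+1)(N+1)}{(\nu+2)^2}.$$
This proves \eqref{rho}. The inequality $\gamma>\rho$ reads $(n-1)\nu>2(\nu+n+1)$, and $n+1=2\nu/a$.
\end{proof}

The projective spaces with $n>3+4/a$ are exactly those of Theorem \ref{thm:two}.

\subsection{Convergence and uniform estimates}\label{sec:conv}
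Let $X$ and $M_s$ $(s=1,2,\dots)$ be closed connected Riemannian manifolds. We write $M_s\to X$ if there are Borel maps $p_s:M_s\to X$ and orthonormal eigenbases $(f_{j,s})_j$ of $M_s$ and $(f^0_j)_j$ of $X$ with the following properties:
\begin{enumerate}
\item the push-forwards by $p_s$ of the normalized volumes converge weakly to the normalized volume of $X$;
\item $\lambda_j(M_s)\to\lambda_j(X)$ and $\sup|f_{j,s}-f_j^0\circ p_s|\to0$ for each $j$.
\end{enumerate}

\begin{lemma}\label{lem:conv}
Suppose that $M_s=(X,g_s)$ with $g_s\to g_0$ in $C^0$. Alternatively, suppose that $\dim M_s=\dim X$, that the Ricci curvatures are uniformly bounded below, and that $M_s$ converges to $X$ in the Gromov--Hausdorff sense. In both cases the volumes converge, and $M_s\to X$ along a subsequence.
\end{lemma}

\begin{proof}
In the first case take $p_s=\mathrm{id}$. The eigenvalues converge by the min-max principle. For fixed $j$, the $f_{j,s}$ are bounded in $H^1$. They are also bounded in a H\"older norm, by the De Giorgi--Nash--Moser estimates \cite[Chapter 8]{GT}. A diagonal subsequence converges uniformly, and weakly in $H^1$, to an orthonormal eigenbasis of $g_0$.

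The second case follows from Colding's volume convergence theorem \cite{Co} and the convergence of eigenvalues and eigenfunctions proved by Cheeger and Colding \cite[Section 7]{CC}.
\end{proof}

From now on we suppress the index $s$ and take it to be large. The constants in $O(\cdot)$ are independent of $s$, and $o(\eps)$ means $\eps$ times a sequence tending to zero. We use the norms $\|\varphi\|_{H^{\pm1}}=\|(1+\Delta)^{\pm1/2}\varphi\|$ on $M$.

Suppose that an orthonormal basis of some eigenspace embeds $X$ in $V=\R^N$, and identify $X$ with its image. The corresponding eigenfunctions of $M$ form a map $\Phi:M\to V$ with $\sup|\Phi-p_s|\to0$. This remains true if $\Phi$ is composed with orthogonal matrices tending to the identity.

\begin{lemma}\label{lem:mult}
Let $F$ be a smooth function on a neighborhood of $X$ in $V$.
\begin{enumerate}
\item Multiplication by $F(\Phi)$ is uniformly bounded on $H^1$ and on $H^{-1}$.
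\item If $F$ vanishes on $X$ and the functions $q_j$ cut out $X$, then
$$\|F(\Phi)\|_{H^1}=O\Big(\sum_j\|q_j(\Phi)\|_{H^1}\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\Phi$ and $\Delta\Phi$ are uniformly bounded, and
$$\int\varphi^2|d\Phi|^2=\int\varphi^2\la\Phi,\Delta\Phi\ra-2\sum_j\int\varphi\,\Phi_j\la\nabla\varphi,\nabla\Phi_j\ra.$$
By the Cauchy--Schwarz inequality, $\int\varphi^2|d\Phi|^2=O(\|\varphi\|_{H^1}^2)$. This gives (1) for $H^1$, and by duality for $H^{-1}$. In (2) we can write $F=\sum F_jq_j$ near $X$ with smooth $F_j$, and apply (1).
\end{proof}

\section{Proofs of Theorems \ref{thm:two} and \ref{thm:finite}}\label{sec4}

\subsection{Proof of Theorem \ref{thm:two}}
We keep the notation of Lemma \ref{lem:model}. Suppose that $M_s\to X$ and
$$\lambda_{N+1}(M_s)\geq r\lambda_N(M_s),\qquad r=2+2/\nu.$$
We shall prove that, for large $s$ and a suitable choice of $\Phi$,
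\begin{equation}\label{goal}
c=c^0,\qquad D=0.
\end{equation}

This suffices. Indeed, \eqref{goal} says that $\lambda_1(M)$ has multiplicity $N$ and that $T(M)=T(X)$. The right-hand side of \eqref{gap} increases strictly with $\lambda_{N+1}/\lambda_1$, so this ratio equals $r$ and equality holds in \eqref{gap}. By Theorem \ref{thm:gap} and \eqref{Nr}, $M$ submerses onto a rescaling of $X$, and the scale factor tends to $1$. In both situations of Lemma \ref{lem:conv} the submersion is a Riemannian covering, and it has one sheet because the volumes converge. So there is no sequence of counterexamples with $\delta\to0$.

\smallskip
\noindent\emph{Step 1: choice of basis.}
We have $c\to c^0$ and $Q\to Q_0$. Using a tubular neighborhood of the orbit $O(N)c^0$, we compose $\Phi$ with orthogonal matrices tending to the identity so that
$$b:=c-c^0$$
is orthogonal to the orbit at $c^0$. This means that the matrix $W_{ij}=\la b_i,c^0_j\ra$ is symmetric. Put
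$$\eps=|b|,\qquad\beta_*=\sum_j|P_*b_j|^2\quad(*=0,1,+,-).$$
Then $\eps\to0$ and $\eps^2=\beta_0+\beta_1+\beta_++\beta_-$.

\smallskip
\noindent\emph{Step 2: comparison with the model.}
We compute $(r-\frac43)\int_X\int_M\la x,\Phi\ra^4$ in two ways. First apply \eqref{sum} on $X$ with $v=\Phi$, and integrate over $M$. Since $|CI|^2=N\beta_0$, we obtain from \eqref{decomp}
$$r\big(N^2+N\beta_0+\|R_I\|^2\big)+(r-1)\Big(\gamma\tr(CP_1C^*)+\sum_j\|R_{c^0_j}\|^2\Big).$$
Next apply \eqref{sum} on $M$ with $v=x$, and integrate over $X$. By \eqref{Q0} we obtain
$$rN^2+(r-1)\big(N\beta_0+\gamma\tr(CP_1C^*)+\theta\beta_+\big)-\tr(\tau Q_0)-\ell(D),$$
where
$$\ell(D)=\int_X\Big(\tfrac43Q(x,x,x,Dx)-\la Dc(x,x),c(x,x)\ra\Big).$$
Equating the two expressions gives the exact identity
\begin{equation}\label{key}
N\beta_0+r\|R_I\|^2+(r-1)\sum_j\|R_{c^0_j}\|^2+\tr(\tau Q_0)+\ell(D)=(r-1)\theta\beta_+.
\end{equation}

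The linear functional $\ell$ on $S$ converges to one that is invariant under the isometries of $X$. Since $V$ is irreducible, the limit is a multiple of the trace. Its value at $I$ is $\frac43\tr Q_0^2-N\gamma^2$, which is positive by \eqref{Q0}. As $D\geq0$, it follows that $\ell(D)$ is at least a fixed positive multiple of $\tr D$.

All terms on the left of \eqref{key} are therefore nonnegative and $O(\eps^2)$. In particular $D=O(\eps^2)$, and $\tau(A,A)=O(\eps^2)$ for $A\perp S_-$. Now
$$q_j(\Phi)=\sum_iW_{ij}\Phi_i+R_{c^0_j},\qquad\|\nabla R_A\|^2=\lambda\big(r\|R_A\|^2+\tau(A,A)\big).$$
Hence $\|q_j(\Phi)\|_{H^1}=O(\eps)$. By Lemma \ref{lem:mult}(2), $\|A(\Phi)\|_{H^1}=O(\eps)$ for $A\in S_-$, so $\tau(A,A)=O(\eps^2)$ for these $A$ too. Since $\tau$ is positive semidefinite, $\tau=O(\eps^2)$. Thus \eqref{polar} becomes
\begin{equation}\label{polar2}
(3r-4)\int R_AR_{A'}=\mathcal R_c(A,A')+O(\eps^2|A||A'|).
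\end{equation}

\smallskip
\noindent\emph{Step 3: the second order terms.}
We need the following computation, which is carried out in Section \ref{sec:app1}.

\begin{proposition}\label{prop:hess}
If $W$ is symmetric, then
$$-\sum_j\mathcal R_c(c^0_j,b_j)=\gamma\beta_++4r\beta_1+\big(4r+(2r-3)\gamma\big)\beta_--(2r-1)\gamma\beta_0+O(\eps^3).$$
\end{proposition}

By \eqref{key}, \eqref{polar2} and \eqref{Q0},
$$\sum_j\|R_{c^0_j}\|^2\leq\theta\beta_+-\frac{N\beta_0}{r-1},\qquad\sum_j\|R_{b_j}\|^2=\theta\beta_++O(\eps^3).$$
We insert these into the inequality $-2\int R_{c_j^0}R_{b_j}\leq\|R_{c_j^0}\|^2+\|R_{b_j}\|^2$, summed over $j$. Evaluating its left-hand side by \eqref{polar2} and Proposition \ref{prop:hess}, we find
\begin{equation}\label{coercive}
(\gamma-\rho)\beta_++4r(\beta_1+\beta_-)+\Big(\frac{(3r-4)N}{2(r-1)}-(2r-1)\gamma\Big)\beta_0\leq O(\eps^3).
\end{equation}
Here $\gamma>\rho$ by Lemma \ref{lem:model}. The coefficient of $\beta_0$ equals
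$$\frac{\nu+1}{\nu(\nu+2)}\big(n(\nu^2-3\nu-8)+6\nu+8\big).$$
This is positive for $\nu\geq5$. The only other case in Theorem \ref{thm:two} is $\R P^8$, where $\nu=9/2$ and the last factor is $25$.

So \eqref{coercive} gives $\eps^2=O(\eps^3)$, and $\eps=0$ for large $s$. Then $D=O(\eps^2)$ vanishes as well, and \eqref{goal} is proved. \qed

\subsection{Proof of Theorem \ref{thm:finite}}
Let $X=\G/\mathsf K$ be an irreducible symmetric space of compact type, with $\G$ the identity component of its isometry group. A symmetric $2$-tensor $\sigma$ satisfies the \emph{Guillemin condition} if $\int_{\mathbb T}\sigma(\zeta,\zeta)=0$ for every maximal flat torus $\mathbb T\subset X$ and every parallel vector field $\zeta$ on $\mathbb T$. The space $X$ is \emph{Guillemin rigid} if every smooth tensor satisfying this condition is a Lie derivative $L_\xi g_0$.

All spaces in Theorem \ref{thm:finite} are Guillemin rigid. This is due to Michel \cite{Mic} and Tsukamoto \cite{Ts} in rank one, and to Gasqui and Goldschmidt \cite{GG} in higher rank. Each of them is also embedded by an eigenspace. Indeed, its points are projection matrices, and the trace-free Hermitian matrices form an irreducible representation of $\G$. By Lemma \ref{lem:conv} and the covering argument used above, Theorem \ref{thm:finite} and its version in Remark \ref{rem:GH} follow from the next result.

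\begin{theorem}\label{thm:general}
Let $X$ be an irreducible symmetric space of compact type which is Guillemin rigid and is embedded by one of its eigenspaces. There is an integer $J$ with the following property. If $M_s\to X$ and $\lambda_j(M_s)=\lambda_j(X)$ for $j\leq J$, then for large $s$ there is a Riemannian submersion with minimal fibers from $M_s$ onto $X$.
\end{theorem}

\begin{proof}
It is enough to prove this along a subsequence. Write $E_\mu$ for the eigenspace of $X$ with eigenvalue $\mu$, and let $E_\lambda$ embed $X$ in $V$. Since the isotropy representation is irreducible, the embedding is homothetic. Its image lies in the sphere $|x|^2=N$.

The argument will use finitely many eigenvalues of $X$, depending only on $X$. We choose $J$ so that $\lambda_J(X)$ exceeds all of them. If $\mu$ is one of them, every eigenvalue of $M$ other than $\mu$ stays a fixed distance away from $\mu$. Also, the map $\Phi$ of Section \ref{sec:conv} is an orthonormal basis of the $\lambda$-eigenspace of $M$.

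\smallskip
\noindent\emph{Step 1: choice of basis.}
Let $U_s\in O(N)$ minimize $\int_M\dist(U_s\Phi,X)^2$. The minimum tends to zero, so a subsequence converges to some $U$ with $UX=X$. Then $U^{-1}U_s$ is also a minimizer, and it tends to the identity. We replace $\Phi$ by $U^{-1}U_s\Phi$.

Let $u:M\to X$ be $\Phi$ followed by the nearest point projection, and put $\eta=\Phi-u$. Then $\eta$ is normal to $X$ at $u$, and minimality gives
\begin{equation}\label{gauge}
\int_M\la\eta,Wu\ra=0\qquad\text{for every skew-symmetric }W.
\end{equation}

\smallskip
\noindent\emph{Step 2: comparison with the model.}
Let $k\geq2$. The homogeneous polynomials of degree $k$ restrict to a $\G$-invariant space of functions on $X$. Choose an orthonormal basis $(\psi_\alpha)$ of this space with $\psi_\alpha\in E_{\mu_\alpha}$, and define polynomials on $V$ by
$$F_\alpha(y)=\int_X\la x,y\ra^k\psi_\alpha(x)\,dx.$$
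The integral operator with kernel $\la x,y\ra^k$ is positive definite on this space. It commutes with $\G$, and hence with $\Delta$. So $F_\alpha|_X\in E_{\mu_\alpha}$, and these restrictions span the same space as the $\psi_\alpha$.

The function $z=\la x,\Phi\ra$ on $X\times M$ is a $\lambda$-eigenfunction in each variable. Integrating by parts in either variable, we get
$$\iint|\nabla^Mz^k|^2=\frac{k^2\lambda}{2k-1}\iint z^{2k}=\iint|\nabla^Xz^k|^2.$$
Since $z^k=\sum_\alpha\psi_\alpha(x)F_\alpha(\Phi)$, this says that
\begin{equation}\label{compare}
\sum_\alpha\int_MF_\alpha(\Phi)\,(\Delta-\mu_\alpha)F_\alpha(\Phi)=0.
\end{equation}

The components of $y\mapsto\int_X\la x,y\ra^kx\,dx$ are combinations of the $F_\alpha$ with $\mu_\alpha=\lambda$. So this map agrees on $X$ with a linear map $L$, which is symmetric. Put
$$q(y)=\int_X\la x,y\ra^kx\,dx-Ly.$$
We claim that the components $q_j$ cut out $X$ when $k$ is odd and large. For $y\in X$ we have $dq_y=k\int_X\la x,y\ra^{k-1}xx^Tdx-L$. Let $Z=\int_X\la x,y\ra^{k-1}dx$, which is independent of $y\in X$. As $k\to\infty$, the probability measure $Z^{-1}\la x,y\ra^{k-1}dx$ has Gaussian concentration at scale $k^{-1/2}$ around $X\cap\{\pm y\}$. Hence $L/Z\to NI$.

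If $v$ is normal to $X$ at $y$ and $v\perp y$, then $\la x,v\ra$ vanishes to second order at the points of concentration. (If $-y\in X$, then $-X=X$ by homogeneity.) It follows that $\la dq_yv,v\ra/Z\to-N|v|^2$. On the other hand, $\la dq_yy,y\ra/Z\to+\infty$. So $dq_y$ is a nondegenerate form on the normal space, which proves the claim.

Fix such a $k$. From now on $\alpha$ runs through the bases for both degrees $2$ and $k$. Define $\eps\geq0$ by
\begin{equation}\label{eps}
\eps^2=\sum_\alpha\sum_{\lambda_j<\mu_\alpha}\Big(\int_MF_\alpha(\Phi)f_j\Big)^2+\sum_{i,j=1}^N\Big(\int_Mq_i(\Phi)\Phi_j\Big)^2,
\end{equation}
where $(f_j)_{j\geq0}$ is the eigenbasis of $M$. These finitely many integrals converge to their counterparts on $X$, which vanish. Thus $\eps\to0$.

Expand \eqref{compare} in the eigenbasis of $M$. The negative terms are $O(\eps^2)$, so the sum of the positive terms is $O(\eps^2)$ as well. Therefore $F_\alpha(\Phi)$ differs from its projection to the $\mu_\alpha$-eigenspace by $O(\eps)$ in $H^1$. Together with the second sum in \eqref{eps}, this gives
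\begin{equation}\label{small}
\|(\Delta-\mu_\alpha)F_\alpha(\Phi)\|_{H^{-1}}=O(\eps),\qquad\|q_j(\Phi)\|_{H^1}=O(\eps).
\end{equation}

\smallskip
\noindent\emph{Step 3: the map $u$ almost commutes with the Laplacians.}
By \eqref{small} and Lemma \ref{lem:mult}(2), every smooth function $F$ on $V$ satisfies
\begin{equation}\label{eta}
\|F(\Phi)-F(u)\|_{H^1}=O(\eps).
\end{equation}
In particular $\|\eta\|_{H^1}=O(\eps)$. We claim that for each $h\in C^\infty(X)$,
\begin{equation}\label{inter}
\|\Delta(h\circ u)-(\Delta h)\circ u\|_{H^{-1}}=O(\eps).
\end{equation}
By \eqref{small} and \eqref{eta}, this holds for $h=x_i$ and for $h=F_\alpha|_X$, and hence for $h=x_ix_j$. The product rule and Lemma \ref{lem:mult}(1) then give
$$\big\|\la\nabla u_i,\nabla u_j\ra-\la\nabla x_i,\nabla x_j\ra\circ u\big\|_{H^{-1}}=O(\eps).$$
Extend a general $h$ smoothly to $V$. Then
$$\Delta(h\circ u)=\sum_i\partial_ih(u)\,\Delta u_i-\sum_{i,j}\partial_i\partial_jh(u)\,\la\nabla u_i,\nabla u_j\ra,$$
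and the same formula holds on $X$. Another application of Lemma \ref{lem:mult}(1) proves \eqref{inter}.

\smallskip
\noindent\emph{Step 4: quantities of second order.}
Consider triples $(\sigma,h,Y)$ consisting of a symmetric $2$-tensor, a function and a $V$-valued function on $X$, all smooth. Define
$$\Lambda(\sigma,h,Y)=\int_M\big(\tr u^*\sigma+h\circ u+\la\eta,Y\circ u\ra\big)-\int_X(\tr\sigma+h).$$
For functions $\varphi,\psi$ on $X$, put $[\varphi,\psi]_\mu=(d\varphi\cdot d\psi,-\mu\varphi\psi,0)$, where the dot is the symmetrized product. Then
$$\Lambda[\varphi,\psi]_\mu=\int_M(\varphi\circ u)(\Delta-\mu)(\psi\circ u)-\int_X\varphi(\Delta-\mu)\psi.$$
The group $\G$ acts on triples, through its actions on $X$ and $V$. A triple is \emph{$\G$-finite} if its translates span a finite-dimensional space. We call the following $\G$-finite triples \emph{elementary}:
\begin{enumerate}
\item[(a)] $(0,1,0)$, and $[\psi,\psi]_\mu$ with $\psi\in E_\mu$;
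\item[(b)] $\sum_j[x_j,Y_j]_\lambda+(0,0,(\mu-\lambda)Y)$, where all $Y_j\in E_\mu$;
\item[(c)] $(0,\la Wx,x\ra,2Wx)$, where $W$ is a constant matrix;
\item[(d)] $(0,0,Y)$, where $Y$ is a $\G$-finite tangent vector field.
\end{enumerate}

On each elementary triple $\Lambda=O(\eps^2)$, provided that $\mu<\lambda_J(X)$ in case (a). We check the four cases.

(a) Clearly $\Lambda(0,1,0)=0$. Write $\psi\circ u=\sum a_jf_j$. By the gap around $\mu$ and \eqref{inter},
$$|\Lambda[\psi,\psi]_\mu|\leq\sum_j|\lambda_j-\mu|a_j^2=O\Big(\sum_j\frac{(\lambda_j-\mu)^2}{1+\lambda_j}a_j^2\Big)=O(\eps^2).$$

(b) Since $(\Delta-\lambda)(u+\eta)=0$, the value of $\Lambda$ is $-\int\la\eta,(\Delta-\mu)(Y\circ u)\ra$. This is $O(\eps^2)$ by \eqref{eta} and \eqref{inter}.

(c) If $W$ is skew-symmetric, the value is $0$ by \eqref{gauge}. If $W$ is symmetric, it is $-\int\la W\eta,\eta\ra$, because $\int\la W\Phi,\Phi\ra=\tr W$.

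(d) The value is $0$, because $\eta$ is normal.

\smallskip
Guillemin rigidity enters only through the next statement, which is proved in Section \ref{sec:app2}.

\begin{proposition}\label{prop:span}
Every $\G$-finite triple is a finite linear combination of elementary triples.
\end{proposition}

\noindent\emph{Step 5: conclusion.}
We express the integrals in \eqref{eps} through $\Lambda$. Let $\nabla^V$ be the gradient in $V$. By Taylor's formula at $u$,
\begin{equation}\label{low1}
\int_Mq_i(\Phi)\Phi_j=\Lambda(0,0,x_j\nabla^Vq_i)+O(\eps^2).
\end{equation}

Next let $F=F_\alpha$, $\mu=\mu_\alpha>\lambda_j$ and $\varphi=f^0_j$. The function $f_j-\varphi\circ u$ tends to $0$ uniformly. By \eqref{inter}, its image under $\Delta-\lambda_j$ tends to $0$ in $H^{-1}$. So it tends to $0$ in $H^1$, and \eqref{small} gives
$$(\lambda_j-\mu)\int_MF(\Phi)f_j=\int_M(\varphi\circ u)(\Delta-\mu)F(\Phi)+o(\eps).$$
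Write $F(\Phi)=F(u)+(F(\Phi)-F(u))$, and in the second term move $\Delta-\mu$ onto $\varphi\circ u$. By \eqref{eta}, \eqref{inter} and Taylor's formula,
\begin{equation}\label{low2}
(\lambda_j-\mu)\int_MF(\Phi)f_j=\Lambda[\varphi,F]_\mu+(\lambda_j-\mu)\Lambda(0,0,\varphi\nabla^VF)+o(\eps).
\end{equation}

The triples in \eqref{low1} and \eqref{low2} lie in a finite-dimensional $\G$-invariant space that depends only on $X$. By Proposition \ref{prop:span}, this space lies in the span of finitely many elementary triples. The eigenvalues occurring in them complete the list used to choose $J$.

By Step 4, every integral in \eqref{eps} is now $o(\eps)$. Hence $\eps=0$ for large $s$. Step 3 then shows that $\Delta(h\circ u)=(\Delta h)\circ u$ for all $h$. A map with this property is a Riemannian submersion with minimal fibers \cite{Wa}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
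(1) The set of parameters at which the metric is isometric to $g_0$ is open by Theorem \ref{thm:finite}. It is closed because the Gromov--Hausdorff distance to $(X,g_0)$ is continuous along the path.

(2) Otherwise the class contains manifolds $M_s$, not isometric to $\C P^n$, whose first $s$ eigenvalues are those of $\C P^n$. By Cheeger--Gromov compactness, a subsequence converges smoothly to a K\"ahler manifold isospectral to $\C P^n$. The limit is isometric to $\C P^n$ by \cite[Theorem 1]{LX}, and this contradicts Theorem \ref{thm:finite}. An isometry can be taken to be holomorphic, since the only parallel complex structures of $g_0$ are the standard one and its conjugate.
\end{proof}

\section{Appendix}\label{sec5}

\subsection{Proof of Proposition \ref{prop:hess}}\label{sec:app1}
By \eqref{Q0}, $\mathcal R_{c^0}(c^0_j,\cdot)=0$. So up to $O(\eps^3)$ only the part of $\mathcal R_{c^0+b}$ that is linear in $b$ contributes. By the total symmetry of $b$ and $c^0$, the linear part of $K$ gives
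$$2\sum_{j,k}\tr(c^0_kc^0_jb_kb_j)=2\sum_l\la K_0b_l,b_l\ra.$$
The linear part of $C^*C$ gives $\tr W^2+\gamma\eps^2$. Since $W$ is symmetric, $\tr W^2=|W|^2=\gamma\beta_1$. Therefore
$$\sum_j\mathcal R_c(c_j^0,b_j)=4(r-1)\sum_l\la K_0b_l,b_l\ra-(2r-3)\gamma(\beta_1+\eps^2)+O(\eps^3).$$

From \eqref{Rc} and \eqref{Q0},
$$2(r-1)K_0=-2r+(2r-4)NP_0+(2r-3)\gamma P_1+\rho P_+.$$
Also $K_0I=C_0C_0^*=\gamma I$. The coefficients of $\beta_0$, $\beta_1$, $\beta_-$ and $\beta_+$ are thus, in this order,
$$(2r-1)\gamma,\qquad-4r,\qquad-4r-(2r-3)\gamma,\qquad2\rho-4r-(2r-3)\gamma.$$
By \eqref{rho}, $2\rho-4r=(2r-4)\gamma$. So the last coefficient is $-\gamma$. \qed

\subsection{Proof of Proposition \ref{prop:span}}\label{sec:app2}
The span of the elementary triples is $\G$-invariant. By Frobenius reciprocity, each isotypic component of the space of triples is finite-dimensional. So it suffices to show that a smooth triple $(\sigma_0,h_0,Y_0)$ vanishes if it is $L^2$-orthogonal to all elementary triples.

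Orthogonality to the triples (a) says that $\int h_0=0$ and that
$$\int\sigma_0(\nabla\psi,\nabla\bar\psi)=\mu\int h_0|\psi|^2\qquad(\psi\in E_\mu\otimes\C).$$
Since $\Delta|\psi|^2=2\mu|\psi|^2-2|\nabla\psi|^2$, the latter condition is equivalent to
\begin{equation}\label{unsplit}
\int(\sigma_0-h_0g_0)(\nabla\psi,\nabla\bar\psi)=\frac12\int|\psi|^2\Delta h_0.
\end{equation}
As in Guillemin's argument \cite{Gu}, we test this on eigenfunctions that concentrate on a flat torus.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at a point $o$, and let $\mathbb T=\exp(\mathfrak a)o$ be a maximal flat torus. Write
$$\mathfrak g_\C=(\mathfrak m\oplus\mathfrak a)_\C\oplus\mathfrak n\oplus\bar{\mathfrak n},$$
where $\mathfrak m$ is the centralizer of $\mathfrak a$ in $\mathfrak k$ and $\mathfrak n$ is the sum of the positive restricted root spaces. Let $\omega$ be a regular dominant element of a suitable lattice in $\mathfrak a$. By the Cartan--Helgason theorem \cite[Chapter V]{He2}, there is a function $\psi$ with $\max|\psi|=1$ which is annihilated by $\mathfrak m$ and $\mathfrak n$ and satisfies $H\psi=i\la\omega,H\ra\psi$ for $H\in\mathfrak a$. Its powers $\psi^l$ are highest weight vectors, and hence eigenfunctions.

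At a maximum point $x=go$ of $|\psi|$ we have $\nabla\psi=i\psi\zeta$ for a real tangent vector $\zeta$. Regard $\zeta$ as an element of $\mathrm{Ad}(g)\mathfrak p\subset\mathfrak g$. The equations satisfied by $\psi$ force $\zeta=\omega$. Elements of $\mathfrak p$ that are conjugate under $\G$ are conjugate under $\mathsf K$ \cite[Chapter VII]{He1}, so we may assume that $g$ centralizes $\omega$. The centralizer of $\omega$ is connected, with Lie algebra $\mathfrak m\oplus\mathfrak a$. Hence $x\in\mathbb T$.

Since $|\psi|$ is invariant under $\exp\mathfrak a$, the normalized measures $|\psi|^{2l}dx$ converge to the uniform measure on $\mathbb T$. Insert $\psi^l$ in \eqref{unsplit}, divide by $l^2\int|\psi|^{2l}$ and let $l\to\infty$. We obtain
$$\int_{\mathbb T}(\sigma_0-h_0g_0)(\omega,\omega)=0.$$
The admissible $\omega$ are Zariski dense in $\mathfrak a$, so $\sigma_0-h_0g_0$ satisfies the Guillemin condition. Therefore $\sigma_0-h_0g_0=L_\xi g_0$ for some vector field $\xi$.

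Let $u_t$ be the flow of $\xi$, and put $h_\xi=-\dv\xi$ and $\sigma_\xi=L_\xi g_0+h_\xi g_0$. For all $\sigma$ and $h$,
\begin{equation}\label{flow}
\frac d{dt}\Big|_{t=0}\int(\tr u_t^*\sigma+h\circ u_t)=\int\big(\la\sigma_\xi,\sigma\ra+h_\xi h\big).
\end{equation}
The left-hand side vanishes for the triples (a), so $(\sigma_\xi,h_\xi)$ also satisfies \eqref{unsplit}. Put $h_1=\Delta(h_0-h_\xi)$. By subtraction, $\int|\psi^l|^2h_1=0$ for all $l$. So $h_1$ integrates to zero over every maximal flat torus.

By Guillemin rigidity again, $h_1g_0$ is a Lie derivative of $g_0$. The scalar curvature $s_0$ is constant, so the formula for its conformal variation gives $\Delta h_1=\frac{s_0}{\dim X-1}h_1$. Now $X$ is Einstein. It is not a sphere, since spheres are not Guillemin rigid. The Lichnerowicz--Obata theorem gives $h_1=0$. As $h_0$ and $h_\xi$ have mean zero, we conclude that
$$(\sigma_0,h_0)=(\sigma_\xi,h_\xi).$$

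Finally, regard $\xi$ as a $V$-valued function. By \eqref{flow}, orthogonality to the triples (b) reads
$$(\mu-\lambda)\int\la\xi+Y_0,Y\ra=0\qquad(Y_j\in E_\mu).$$
So $\xi+Y_0=W_0x$ for a constant matrix $W_0$. Orthogonality to (c) with $W$ symmetric reads $\int\la\xi+Y_0,Wx\ra=0$, so $W_0$ is skew-symmetric. Taking $W=W_0$ in (c) then gives $\int\la Y_0,W_0x\ra=0$. By (d), $Y_0$ is normal to $X$. Hence
$$\int|Y_0|^2=\int\la Y_0,W_0x-\xi\ra=0.$$
Thus $Y_0=0$, and $\xi=W_0x$ is a Killing field. It follows that $\sigma_0=0$ and $h_0=0$. \qed

\end{document}
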